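# Kurihara's formula and the Brumer–Stark conjecture from the classical main conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dasgupta and Kakde proved Kurihara's formula for the Fitting ideal of the dual minus class group, and with it the Brumer–Stark conjecture away from 2. We give a short proof of the full theorem. It starts from Wiles's 1990 main conjecture, for one character at a time and with $p$ inverted. Earlier deductions from that theorem needed hypotheses on $\mu$-invariants and on trivial zeros. We remove the first with Chebotarev's and Ramsey's theorems, and the second with a refinement of Brauer induction.

## 1. Introduction

Let $F$ be totally real and $H/F$ a finite abelian CM extension with group $G$. Let $T$ be a finite set of primes unramified in $H$, such that no root of unity $\neq1$ in $H$ is congruent to 1 modulo all primes above $T$. For a finite set $S$ of finite primes disjoint from $T$ and a character $\psi$ of finite order, put
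$$\theta_S^T(\psi)=L(\psi^{-1},0)\prod_{v\in S}(1-\psi^{-1}(v))\prod_{v\in T}(1-\psi^{-1}(v)\mathrm Nv),$$
where $\psi^{-1}(v)=0$ if $\psi$ is ramified at $v$. Define $\Theta_S^T\in\mathbf Q[G]$ by $\psi(\Theta_S^T)=\theta_S^T(\psi)$.

Let $I_v\subset G$ be the inertia group, $n_v$ the sum of its elements, $e_v=n_v/|I_v|$, and $\sigma_v$ a Frobenius element. Write $\#$ for the involution $g\mapsto g^{-1}$, and $\vee$ for the Pontryagin dual with the contragredient action. Minus parts are taken after inverting 2.

**Theorem 1** ([DK, Theorem 1.4], conjectured in [Ku]).
$$\mathrm{Fitt}_{\mathbf Z[G]^-}\big(\mathrm{Cl}^T(H)^{\vee,-}\big)=(\Theta_\emptyset^T)^\#\prod_{v\text{ ramified}}(n_v,\ 1-\sigma_ve_v).$$

The product is over finite primes. In particular $\Theta_S^T$ annihilates $\mathrm{Cl}^T(H)\otimes\mathbf Z[1/2]$ when $S$ contains the ramified primes. This is the Brumer–Stark conjecture away from 2.

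### Previous work

The proof in [DK], and its extension to the prime 2 in [DKSW], apply Ribet's method to group ring valued Hilbert modular forms. They need Silliman's geometric results [Si], constant terms of Eisenstein series at all cusps, extra congruences coming from trivial zeros, and generalized Ritter–Weiss modules. The later papers [BBDS, DKS, JN, N2] take these results as input. I know of no unconditional proof by another route. (I have not had access to the text of the recent preprint [Hor], and use nothing from it.)

Deductions from Wiles's main conjecture [W1] met two obstacles.

1. Passing from single characters to the group ring required Iwasawa's conjecture $\mu=0$.
2. Descent from the cyclotomic tower loses information at trivial zeros.

Thus Greither and Popescu [GP] prove the $p$-part of $(\Theta_S^T)^\#\in\mathrm{Fitt}$ assuming that $\mu=0$ and that $S$ contains the $p$-adic primes. Burns [Bu] assumes $\mu=0$ and the Gross–Kuz'min conjecture. Wiles's method of auxiliary primes [W2, G1, N1] treats trivial zeros, but excludes certain fields related to $F(\mu_p)$. Greither [G2] obtained a version of Theorem 1 from the equivariant Tamagawa number conjecture.

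### What is new

We remove both obstacles directly.

* In §3 we find twists whose $\mu$-invariants are tiny, and use Ramsey's theorem to show that the untwisted situation is a limit of twisted ones. This gives the equivariant divisibility without assuming $\mu=0$.
* In §4 we use auxiliary primes for all characters that do not factor through $F(\mu_{p^\infty})$. An induction lemma reduces the remaining characters to these and to Dirichlet characters of $p$-power conductor, which have no trivial zero.

Theorem 1 is then a computation of minors (§5).

The deep inputs are Wiles's theorem and the integrality theorem of Deligne–Ribet and Cassou-Noguès, both stated in §2. Otherwise we use standard class field theory, Galois cohomology and the class number formula. Wiles's theorem is itself proved with modular forms, and [DK] does not assume it. But it addresses neither obstacle above, and we do no further work with modular forms. No result of [DK] or its sequels is used.

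The idea of §4.1 is due to Wiles [W2] and Greither [G1], and related limits appear in [BBDS, DKS]. The reciprocity law in §3.2 is that of a triple Massey product. The count in Lemma 9 is modelled on Brauer's proof of Frobenius's theorem [Br], and a variant of Brauer induction in a similar spirit appears in [DH]. The minors in §5 follow the pattern of [G2], [Ku] and [DK, Appendix B].

## 2. Preliminaries

Fix an odd prime $p$ and an isomorphism $\mathbf C\cong\overline{\mathbf Q}_p$. Let $F_\infty/F$ be the cyclotomic $\mathbf Z_p$-extension, $\omega$ the Teichmüller character, and $\mathrm{Fr}_v$ an arithmetic Frobenius. From now on $S,T$ are disjoint finite sets of finite primes. The primes in $T$ are prime to $p$ and unramified in all representations considered.

### 2.1 Selmer complexes

We use the standard properties of Galois cohomology found in [NSW, Ne]: perfectness, base change, Shapiro's lemma, local and Poitou–Tate duality, and Tate's Euler characteristic formulas.

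Let $M$ be a $p$-adic Galois module. Choose a finite set $\Sigma$ containing $S$, $T$, the $p$-adic primes and the primes where $M$ ramifies. Let $G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$ and $\infty$. Put
$$U_v(M)=\big[M^{I_v}\xrightarrow{1-\mathrm{Fr}_v^{-1}}M^{I_v}\big]\quad\text{(degrees }0,1),$$
$$C_S^T(M)=\mathrm{Cone}\Big(R\Gamma(G_\Sigma,M)\oplus\bigoplus_{v\in\Sigma\setminus(S\cup T)}U_v(M)\to\bigoplus_{v\in\Sigma\setminus T}R\Gamma(F_v,M)\Big)[-1].$$
This complex describes classes that are trivial at $S$, unrestricted at $T$ and unramified elsewhere. It is independent of $\Sigma$. Enlarging $S$ or $T$ gives exact triangles
$$U_v(M)[-1]\to C_{S\cup v}^T(M)\to C_S^T(M),\tag{1}$$
$$C_S^T(M)\to C_S^{T\cup v}(M)\to U_v(M(-1))[-1].\tag{2}$$

Let $B$ be a reduced complete Noetherian local ring with finite residue field of characteristic $p$. Let $\kappa:G_F\to B^\times$ be a continuous totally odd character factoring through $\mathrm{Gal}(KF_\infty/F)$, with $K/F$ finite abelian. Call $(S,T)$ *admissible* if $\kappa$ is unramified outside $S$, and $T\ne\emptyset$ in case $\kappa\equiv\omega$ modulo the maximal ideal.

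For admissible $(S,T)$, the complex $C_S^T(B(\kappa))$ is perfect and commutes with base change. Over the residue field, its $H^0$ and its Euler characteristic vanish because $\kappa$ is odd. Its $H^3$ vanishes by Poitou–Tate duality and the condition on $T$. Hence
$$C_S^T(B(\kappa))\simeq[P^1\xrightarrow{A}P^2]\quad\text{(degrees }1,2),$$
with $P^1,P^2$ free of equal rank. Define
$$D(\kappa)=\mathrm{Hom}(\det P^2,\det P^1),\qquad\delta_S:D(\kappa)\to B,\quad z\mapsto\det A\circ z.$$
The line $D(\kappa)$ and the map $\delta_S$ respect quasi-isomorphisms and base change, and are multiplicative in exact triangles [KM].

The two terms of $U_v$ are equal, so its determinant line is canonically trivial. We use (1) to identify the lines $D(\kappa)$ for different $S$. Then
$$\delta_{S\cup v}=(1-\kappa(\mathrm{Fr}_v)^{-1})\,\delta_S.\tag{3}$$

Let $\psi$ be odd of finite order, with values in the integers $O$ of a finite extension $E/\mathbf Q_p$. Then $U_v(E(\psi))=0$ at ramified $v$, so $\delta_S$ is defined on $D(\psi)[1/p]$ for *every* $S$. The complex $C_\emptyset^T(E(\psi))$ is acyclic, since its $H^1$ vanishes by finiteness of ray class groups. Thus $\delta_\emptyset:D(\psi)[1/p]\to E$ is bijective.

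### 2.2 The analytic inputs

**Integrality** ([DR, CN]). *If $K/F$ is finite abelian and unramified outside $S$ and $\infty$, and $v\notin S$ is prime to $p$, then $(1-\sigma_v^{-1}\mathrm Nv)\Theta_S^\emptyset\in\mathbf Z_p[\mathrm{Gal}(K/F)]$.*

Passing to the limit and applying $\kappa$ gives $\theta_S^T(\kappa)\in B$ for admissible $(S,T)$. (If $T=\emptyset$, choose $v$ so that $1-\kappa(\mathrm{Fr}_v)^{-1}\mathrm Nv$ is a unit.) These elements commute with base change and satisfy the analogue of (3).

**Wiles's theorem** ([W1, Theorem 1.3]). *Let $\varphi$ be a totally even character of finite order whose field $F_\varphi$ is linearly disjoint from $F_\infty$. Let $\mathfrak X$ be the Galois group of the maximal abelian pro-$p$ extension of $F_\varphi F_\infty$ unramified outside $p$. Let $\gamma$ generate $\mathrm{Gal}(F_\varphi F_\infty/F_\varphi)$, with cyclotomic image $\langle\gamma\rangle\in1+p\mathbf Z_p$. Write*
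$$L_p(1-n,\varphi)=(G_\varphi/H_\varphi)(\langle\gamma\rangle^n-1),$$
*where $H_\varphi(X)=X$ if $\varphi=1$, and $H_\varphi=1$ otherwise. Then the characteristic polynomial of $\gamma-1$ on $(\mathfrak X\otimes\overline{\mathbf Q}_p)^\varphi$ equals $G_\varphi(X)$ up to a unit of $O[[X]][1/p]$.*

Put $\Lambda=O[[s]]$, and let $\iota:\mathrm{Gal}(F_\infty/F)\to(1+s)^{\mathbf Z_p}$ be an injective character. We use the following standard reformulation.

**Proposition 2.** *Let $\psi$ be odd of finite order and $(S,T)$ admissible for $\psi\iota$. Then $\theta_S^T(\psi\iota)$ and $\delta_SD(\psi\iota)$ generate the same nonzero ideal of $\Lambda[1/p]$.*

*Proof.* Put $\varphi=\psi^{-1}\omega$. After base change and twisting by a finite order character of $\mathrm{Gal}(F_\infty/F)$, we may assume that $\varphi$ is as in Wiles's theorem and $\iota(\gamma)=1+s$. Put $X=\langle\gamma\rangle(1+s)^{-1}-1$.

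First let $S$ consist of the primes ramified in $\psi\iota$, and take $T=\emptyset$. Interpolation gives $\theta_S^\emptyset(\psi\iota)=G_\varphi(X)/H_\varphi(X)$. The group $H^i(C_S^\emptyset(\Lambda(\psi\iota)))$ is dual to $H^{3-i}(G_S,\Lambda(\psi\iota)^\vee(1))$. After inverting $p$, inflation–restriction therefore identifies $H^3$ with $\Lambda/H_\varphi(X)$, and $H^2$ with $\mathfrak X^\varphi$, on which $\gamma-1$ acts as $X$. (Primes $v\nmid p$ where $\varphi$ ramifies contribute nothing to the $\varphi$-part.) The module $H^1$ is torsion-free of rank zero, so it vanishes.

Thus $\theta_S^\emptyset(\psi\iota)$ generates the alternating product of the characteristic ideals. By (1) and (2), enlarging $S$ and $T$ multiplies both sides by the same Euler factors. ∎

### 2.3 Auxiliary characters

Choose $\Sigma$ large enough that $\mathcal O_{F,\Sigma}$ has trivial class group, and put $\mathcal U=\mathcal O_{F,\Sigma}^\times$. Let $q$ be a power of $p$ and $\zeta$ a primitive $q$th root of unity.

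**Lemma 3.** *Let $m\in\{0,1\}$ and $\ell\notin\Sigma$. Suppose $\mathrm{Fr}_\ell$ fixes $\zeta$ and multiplies $x^{1/q}$ by $\zeta^{m\sum_{v\in\Sigma}\mathrm{ord}_vx}$ for all $x\in\mathcal U$. Then there is a character $\eta:G_F\to\mathbf Z/q$, unramified outside $\ell$ and surjective on inertia at $\ell$, with $\eta(\mathrm{Fr}_v)=m$ for all $v\in\Sigma$.*

*Proof.* The idele class group is $\big(\prod_{v\in\Sigma\cup\infty}F_v^\times\times\prod_{v\notin\Sigma}\mathcal O_v^\times\big)/\mathcal U$. Take
$$\eta(x)=m\sum_{v\in\Sigma}\mathrm{ord}_vx_v-\log_\zeta\Big(\frac{x_\ell}{\ell}\Big)_q,$$
using the $q$th power residue symbol. By hypothesis $\eta$ kills $\mathcal U$. ∎

## 3. The equivariant divisibility without $\mu=0$

Let $K/F$ be a finite abelian CM extension. Write $\mathrm{Gal}(KF_\infty/F)=\Delta\times P\times\gamma^{\mathbf Z_p}$, with $P$ a finite $p$-group and $|\Delta|$ prime to $p$. An odd character $\chi$ of $\Delta$ determines a local factor
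$$\mathcal R=O[P][[s]],\qquad O=\mathbf Z_p[\chi],\quad\gamma=1+s,$$
of the Iwasawa algebra. Let $\kappa:G_F\to\mathcal R^\times$ be the tautological character.

**Theorem 4.** *If $(S,T)$ is admissible, then $\theta_S^T(\kappa)\in\delta_SD(\kappa)$.*

### 3.1 Choosing primes

Fix $\Sigma\supset S\cup T$ as in §2.3. Put $k=O/p$ and $\Omega=k((s))$. Let $\bar\kappa:G_\Sigma\to\Omega^\times$ be the reduction of $\kappa$, with $P$ sent to 1, and put $\tau=\bar\kappa^{-1}\omega$. Thus $\bar\kappa$ is odd and $\tau$ is even.

No finite prime splits completely in $F_\infty$, so both characters are nontrivial on every decomposition group at a finite prime. Hence their local $H^0$ vanishes, and *all their local cohomology vanishes at $v\nmid p$*.

Put $r=\dim_\Omega H^1(G_\Sigma,\Omega(\tau))$. By duality and the Euler characteristic formula, $H^2$ and $H^1$ of $C_\Sigma^\emptyset(\Omega(\bar\kappa))$ both have dimension $r$. The latter is the space of classes in $H^1(G_\Sigma,\Omega(\bar\kappa))$ that are locally trivial at $\Sigma$. Choose

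* a column $c$ of $r$ cocycles representing a basis of $H^1(G_\Sigma,\Omega(\tau))$;
* a row $c'$ of $r$ cocycles representing a basis of these locally trivial classes.

The $r\times r$ matrix $c\cup c'$ is locally trivial at $\Sigma$. Since $\mathcal O_{F,\Sigma}$ has trivial class group, $H^2(G_\Sigma,\mu_p)$ injects into the sum of the local groups. So there is a continuous cochain $b:G_\Sigma\to M_r(\Omega(\omega))$ with $db=-c\cup c'$, that is,
$$b(gh)=b(g)+\omega(g)b(h)+\bar\kappa(g)c(g)c'(h).\tag{4}$$
For $\bar\kappa(g)\neq1$ define
$$\beta(g)=b(g)-\frac{\bar\kappa(g)}{\bar\kappa(g)-1}\,c(g)c'(g)\in M_r(\Omega).$$

Put $\nu=r|P|$, and fix $q\geq p$ with $[\mathbf Q_p(\zeta):\mathbf Q_p]>\nu$. Let $e=[F(\zeta,\mathcal U^{1/q}):F]$. The set
$$W=\{g\in G_\Sigma:\ g\text{ fixes }F(\zeta,\mathcal U^{1/q}),\ \ \kappa(g)\in\gamma^{e\mathbf Z_p^\times}\}$$
is open. It contains the $e$th power of any element mapping to $\gamma$, so it is nonempty.

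**Lemma 5.** *There are distinct primes $\ell_1,\ell_2,\ldots\notin\Sigma$, with Frobenius elements $\mathrm{Fr}_i\in W$, such that every nontrivial $\mathbf F_p$-linear combination of the matrices $\beta(\mathrm{Fr}_i)$ is invertible.*

*Proof.* Let $G'=\ker\kappa\cap\ker\omega\subset G_\Sigma$. The quotient $G_\Sigma/G'$ is abelian and $\tau,\bar\kappa$ are nontrivial, so restriction to $G'$ is injective on $H^1$. Hence $c(G')$ and $c'(G')$ each span $\Omega^r$.

If $j$ is a complex conjugation and $g\in G'$, then $(c,c')$ takes the value $(2c(g),0)$ on $g\cdot jgj^{-1}$. So we can choose $g_i,h_i\in G'$ for $1\le i\le r$ such that the $c(g_i)$ form a basis, the $c'(h_i)$ form a basis, and $c'(g_i)=0$. The matrix $Q=\sum_ic(g_i)c'(h_i)$ is invertible.

By (4), $b([g,h])=c(g)c'(h)-c(h)c'(g)$ for $g,h\in G'$. For $\sigma\in G_\Sigma$, put $y_\sigma=\prod_i[\sigma g_i\sigma^{-1},h_i]$. Then $b(y_\sigma)=\tau(\sigma)Q$, and $c,c'$ vanish on $y_\sigma$. As $G'$ fixes $\zeta$, its commutators fix $F(\zeta,\mathcal U^{1/q})$. So for $g\in W$,
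$$y_\sigma g\in W,\qquad\beta(y_\sigma g)=\beta(g)+\tau(\sigma)Q.$$

Suppose $\ell_1,\ldots,\ell_{n-1}$ are chosen. Consider the $g\in W$ for which $\beta(g)+Q'$ is invertible for each of the finitely many $\mathbf F_p$-combinations $Q'$ of the earlier matrices. They form an open set. It is nonempty, because $\tau$ takes infinitely many values and each $\det(\beta(g)+Q'+xQ)$ is a nonzero polynomial in $x$. Chebotarev's theorem supplies $\ell_n$. ∎

Let $\eta_i$ be the character attached to $\ell_i$ by Lemma 3 with $m=0$. It is trivial on the decomposition groups at $\Sigma$. Put $\varpi=\zeta-1$ and $\mathcal R'=\mathcal R[\zeta]$. For a finite set $I$ of indices, put
$$\eta_I=\sum_{i\in I}\eta_i,\qquad\kappa_I=\kappa\zeta^{\eta_I},\qquad S_I=S\cup\{\ell_i:i\in I\},\qquad\theta_I=\theta_{S_I}^T(\kappa_I)\in\mathcal R'.$$
Let $a_I\in\mathcal R'$ be the image under $\delta_{S_I}$ of a basis of $D(\kappa_I)$.

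### 3.2 The twists have small $\mu$-invariant

**Lemma 6.** *If $I\neq\emptyset$, then $\varpi^\nu\theta_I\in a_I\mathcal R'$.*

*Proof.* Put $\eta=\eta_I\bmod p$ and $\Sigma'=\Sigma\cup S_I$. By local vanishing at the $\ell_i$, the entries of $c$ are also a basis of $H^1(G_{\Sigma'},\Omega(\tau))$.

*Step 1: cup product with $\eta$ is injective on this space.* Suppose $\eta\cup\lambda c=-dy$ for a row vector $\lambda\in\Omega^r$ and a cochain $y$. Then
$$w=\eta\cup\lambda b+y\cup c'$$
is a row of 2-cocycles with values in $\Omega\otimes\mu_p$. Its local invariants sum to zero.

At $v\in\Sigma$ we have $\eta=0$, so $y$ is a cocycle, while $c'$ is a coboundary. The invariant is therefore zero.

At $\ell_i$ we have $c'=dm$ with $m=c'(\mathrm{Fr}_i)/(\bar\kappa(\mathrm{Fr}_i)-1)$. There
$$w+d(y\cup m)=\eta\cup\lambda(b-c\cup m).$$
The cocycle $b-c\cup m$ is an unramified homomorphism with value $\beta(\mathrm{Fr}_i)$ at Frobenius, and $\eta$ is ramified. So the invariant is $m_i\lambda\beta(\mathrm{Fr}_i)$ for some $m_i\in\mathbf F_p^\times$.

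Hence $\lambda\sum_{i\in I}m_i\beta(\mathrm{Fr}_i)=0$, and Lemma 5 gives $\lambda=0$.

*Step 2: the image $a_I^0$ of $a_I$ in $\Lambda'=O[\zeta][[s]]$ under $P\mapsto1$ has $\varpi$-adic valuation $r$.* This valuation is the length of
$$Y=H^2(C_{S_I}^T(\mathcal R'(\kappa_I)))\otimes_{\mathcal R'}\Lambda'_{(\varpi)}.$$
For $n=1,2$ we have $\Lambda'_{(\varpi)}/\varpi^n=\Omega[\varpi]/\varpi^n$, and $\kappa_I$ becomes $\bar\kappa(1+\varpi\eta)$. Local conditions away from $p$ are immaterial for these modules, by local vanishing.

By duality, $Y/\varpi Y$ is therefore dual to $H^1(G_{\Sigma'},\Omega(\tau))$. Likewise $Y/\varpi^2Y$ is dual to $H^1$ of a self-extension of $\Omega(\tau)$ whose connecting map is $\pm\eta\cup{}$. By Step 1, both have dimension $r$. Nakayama's lemma gives $\varpi Y=0$, so $Y$ has length $r$.

*Step 3.* In $\mathcal R'=\Lambda'[P]$ we have $a_I^{|P|}\equiv(a_I^0)^{|P|}\pmod p$. Since $\varpi^{\nu+1}\mid p$, it follows that $a_I^{|P|}=\varpi^\nu f$, where $f\bmod\varpi$ is a nonzero element of $k[[s]]$. In particular $f$ is a non-zerodivisor on $\mathcal R'/\varpi$.

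Proposition 2, applied to each character of $P$, shows that $\theta_I/a_I\in\mathcal R'[1/p]$. Moreover
$$f\cdot\varpi^\nu\theta_I/a_I=a_I^{|P|-1}\theta_I\in\mathcal R'.$$
Multiplication by $f$ is injective on $\mathcal R'[1/p]/\mathcal R'$, so $\varpi^\nu\theta_I/a_I\in\mathcal R'$. ∎

### 3.3 Proof of Theorem 4

Put $t=1-\gamma^{eq}$. It is a non-zerodivisor on $\mathcal R'/\varpi$, so
$$\varpi^j\mathcal R'[1/t]\cap\mathcal R'=\varpi^j\mathcal R'\qquad(j\geq0).\tag{5}$$

For $n\ge1$, consider the character $\tilde\kappa=\kappa\prod_{i\le n}X_i^{\eta_i}$ with values in
$$\mathcal B=\mathcal R[X_1,\ldots,X_n]/(X_1^q-1,\ldots,X_n^q-1).$$
For $I\subset\{1,\ldots,n\}$, it specializes to $\kappa_I$ on setting $X_i=\zeta$ for $i\in I$ and $X_i=1$ otherwise. Choose a basis $\xi$ of $D(\tilde\kappa)$, and use its specializations to define the $a_I$. Then $a_\emptyset\in\mathcal R$ generates $\delta_SD(\kappa)$.

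Lift $\mathrm{Fr}_i$ to a Frobenius element in $G_F$, and put $\mathcal E_i=1-\tilde\kappa(\mathrm{Fr}_i)^{-1}$. This divides $1-\kappa(\mathrm{Fr}_i)^{-q}$, which is a unit multiple of $t$ because $\mathrm{Fr}_i\in W$. With $\tilde S=S\cup\{\ell_1,\ldots,\ell_n\}$, define
$$f=\frac{\big(\delta_{\tilde S}\xi,\ \theta_{\tilde S}^T(\tilde\kappa)\big)}{\mathcal E_1\cdots\mathcal E_n}\in\mathcal B[1/t]^2.$$
In the specialization $f_I$, the factors $\mathcal E_i$ with $i\notin I$ cancel, by (3). Thus $f_I$ equals $(a_I,\theta_I)$ times a scalar in $t^{-|I|}\mathcal R'$, and $f_\emptyset=(a_\emptyset,\theta_\emptyset)$.

The alternating sum $\sum_{I\subset J}(-1)^{|J\setminus I|}f_I$ is divisible by $\varpi^{|J|}$ in $\mathcal R'[1/t]^2$. Indeed, the corresponding sum for a monomial $\prod X_i^{k_i}$ is $\prod_{i\in J}(\zeta^{k_i}-1)$. By (5), the sum equals $(\varpi/t)^{|J|}g_J$ with $g_J\in\mathcal R'^2$. Möbius inversion gives
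$$f_I-f_\emptyset=\sum_{\emptyset\ne J\subset I}(\varpi/t)^{|J|}g_J.\tag{6}$$

Fix $N\geq1$. Choose a power $m$ of $p$ with $\varpi^N\mid\binom mj$ for $0<j<N$. Colour each $J$ with $0<|J|<N$ by $g_J\bmod(\varpi^N,t^{2N})$. The set of colours is finite and independent of $n$. By Ramsey's theorem, for large $n$ there is a set $I$ of size $m$ on whose subsets the colour depends only on the size.

For $0<j<N$, the sum of the $g_J$ over the $j$-element subsets of $I$ then lies in $(\varpi^N,t^{2N})\mathcal R'^2$. By (6), both coordinates of $f_I-f_\emptyset$ lie in $\varpi^N\mathcal R'[1/t]+t^N\mathcal R'$.

By Lemma 6, $\varpi^\nu\theta_I=u_Ia_I$ with $u_I\in\mathcal R'$. So the linear form $(x,y)\mapsto\varpi^\nu y-u_Ix$ kills $f_I$. Applying it to $f_\emptyset$ and using (5), we get
$$\varpi^\nu\theta_\emptyset\in(a_\emptyset,\varpi^N,t^N)\mathcal R'.$$
This holds for all $N$, so $\varpi^\nu\theta_\emptyset\in a_\emptyset\mathcal R'$ by Krull's intersection theorem.

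Finally, $\mathcal R'$ is free over $\mathcal R$ on the $\varpi^i$ with $0\le i<[\mathbf Q_p(\zeta):\mathbf Q_p]$. Comparing coefficients of $\varpi^\nu$ gives $\theta_\emptyset\in a_\emptyset\mathcal R$. ∎

## 4. Trivial zeros

Let $\psi$ be odd of finite order. By Proposition 2, there is a unique basis of $D(\psi\iota)[1/p]$ that $\delta_S$ maps to $\theta_S^T(\psi\iota)$. By (3), it is independent of the admissible set $S$. Let $z(\psi)\in D(\psi)[1/p]$ be its specialization at $s=0$, and put
$$\varepsilon(\psi)=\delta_\emptyset z(\psi)\big/\theta_\emptyset^T(\psi)\in E^\times.$$
Then $\delta_Sz(\psi)=\varepsilon(\psi)\theta_S^T(\psi)$ for every $S$.

The number $\varepsilon(\psi)$ is independent of $\iota$, by base change. It is also independent of $T$. Indeed $1-\psi^{-1}(v)\mathrm Nv\ne0$, so the first map in (2) is a quasi-isomorphism after localizing at $(s)$. Adding $v$ to $T$ therefore multiplies numerator and denominator by this same factor.

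**Corollary 7.** *Let $\kappa:G_F\to B^\times$ be odd of finite order, with $B$ finite over $\mathbf Z_p$. There is $z(\kappa)\in D(\kappa)$ with the following property: each $\mathbf Z_p$-algebra map $B\to\overline{\mathbf Q}_p$ sends $z(\kappa)$ to $z(\psi)$, where $\psi$ is the image of $\kappa$.*

*Proof.* Let $K$ be the field cut out by $\kappa$. Then $\kappa$ induces a map $\mathcal R\to B$ for a ring $\mathcal R$ as in §3. Theorem 4 gives an element of the line over $\mathcal R$ that $\delta_S$ maps to $\theta_S^T$. Under $\psi\iota:\mathcal R\to\Lambda$ it becomes the basis above, by uniqueness. Take its image in $D(\kappa)$. ∎

**Theorem 8.** *For every totally real $F$ and every odd $\psi$ of finite order, $\varepsilon(\psi)=1$.*

### 4.1 Characters that are nontrivial on $G_{F(\mu_{p^\infty})}$

Let $\psi$ be such a character and $K$ its field. Let $S$ consist of the $p$-adic primes and the primes ramified in $K$. Put $J=\{v\in S:\psi(v)=1\}$. Choose $\Sigma\supset S\cup T$ as in §2.3, and let $q$ be any power of $p$.

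Complex conjugation is central in $\mathrm{Gal}(K(\mu_q)/F)$ and inverts $\mu_q$. Hence $H^1(\mathrm{Gal}(K(\mu_q)/F),\mu_q)=0$, and Kummer theory gives
$$\mathrm{Gal}\big(K(\mu_q,\mathcal U^{1/q})/K(\mu_q)\big)=\mathrm{Hom}(\mathcal U,\mu_q).$$
Start with an element of $G_{F(\mu_q)}$ on which $\psi\neq1$. We may adjust it by an element of $G_{K(\mu_q)}$ to have any prescribed Kummer character. So Chebotarev's theorem gives a prime $\ell$ with $\psi(\ell)\ne1$ that satisfies Lemma 3 with $m=1$. Let $\eta$ be the resulting character.

Take $B=O[X]/(X^q-1)$, $\kappa=\psi X^\eta$ and $S'=(S\setminus J)\cup\{\ell\}$. Put
$$d=\delta_{S'}z(\kappa)-\theta_{S'}^T(\kappa)\in B.$$
Since $S$ contains the $p$-adic primes, $\delta_{S\cup\ell}z(\kappa)=\theta_{S\cup\ell}^T(\kappa)$ by construction. By (3), this says $(1-X^{-1})^{|J|}d=0$.

Thus $d$ vanishes at every $q$th root of unity other than 1. It is therefore a multiple of $1+X+\cdots+X^{q-1}$, and
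$$d(1)=(\varepsilon(\psi)-1)\cdot\theta_{S\setminus J}^T(\psi)\cdot(1-\psi^{-1}(\ell))\in qO.$$
The last two factors are nonzero and take finitely many values as $q$ varies. Letting $q\to\infty$ gives $\varepsilon(\psi)=1$.

### 4.2 An induction lemma

**Lemma 9.** *Let $\mathcal G$ be a finite group and $\mathcal N$ a normal subgroup with cyclic quotient. Let $\mathcal I$ be the $\mathbf Z$-span of the characters $\mathrm{Ind}_U^{\mathcal G}\varphi$, with $\varphi$ linear and nontrivial on $U\cap\mathcal N$. Then every character of $\mathcal G$ is congruent modulo $\mathcal I$ to a virtual character of $\mathcal G/\mathcal N$.*

*Proof.* Write $[U]$ for $\mathrm{Ind}_U^{\mathcal G}1$ modulo $\mathcal I$, and $[x]$ for $[\langle x\rangle]$. The group $\mathcal I$ is stable under multiplication by characters of $\mathcal G/\mathcal N$. By Mackey's formula, taking $\mathcal N$-invariants kills $\mathcal I$.

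*(a) If $U$ is solvable and $U=\langle x\rangle(U\cap\mathcal N)$, then $[U]=[x]$.*

We may assume $U=\mathcal G$, and we induct on $|\mathcal N|$. If $\mathcal N\ne1$, choose an abelian normal subgroup $1\ne Z\subset\mathcal N$ of $\mathcal G$. The inductive hypothesis for $\mathcal G/Z$ gives $[\mathcal G]=[\langle x\rangle Z]$.

The group $\langle x\rangle Z$ is metabelian, so its irreducible characters are induced from linear ones. The constituents of $\mathrm{Ind}_{\langle x\rangle}^{\langle x\rangle Z}1-1$ have no $Z$-invariants. So each is induced from a linear character that is nontrivial on the intersection of its domain with $Z$. Hence $[\langle x\rangle Z]=[x]$.

*(b) $[x]$ depends only on the coset $x\mathcal N$.*

Fix $g$, and let $A=\{x\in g\mathcal N:[x]=[g]\}$. Let $Q$ be a Sylow subgroup of $\mathcal N$. For $x\in A$, let $Q_x$ be the largest subgroup of $Q$ normalized by $x$. Applying (a) to $\langle x\rangle Q_x$ shows that $xQ_x\subset A$. For $x'\in xQ_x$ we have $Q_{x'}=Q_x$, so the sets $xQ_x$ partition $A$.

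The group $Q$ permutes these sets by conjugation. If $y\in Q$ stabilizes $xQ_x$, then $x$ normalizes $\langle Q_x,y\rangle$, so $y\in Q_x$. Thus the stabilizer is exactly $Q_x$, and each orbit covers $|Q|$ elements of $A$.

So $|Q|$ divides $|A|$ for every Sylow subgroup $Q$. Hence $|\mathcal N|$ divides $|A|$, and $A=g\mathcal N$.

*(c) Conclusion.* Let $g$ generate $\mathcal G/\mathcal N$. By Brauer's theorem, the characters $\mathrm{Ind}_U^{\mathcal G}\varphi$ with $U$ nilpotent and $\varphi$ linear span all virtual characters. Each either lies in $\mathcal I$, or has the form $\alpha\,\mathrm{Ind}_U^{\mathcal G}1$ with $\alpha$ a character of $\mathcal G/\mathcal N$ extending $\varphi$.

By (a) and (b), $[U]=[g^i]$ for some $i$. Also $[g^i]$ is a sum of characters induced from $\langle g\rangle$, to which the same alternative applies. Therefore every virtual character is congruent to $\alpha[g]$ for some virtual character $\alpha$ of $\mathcal G/\mathcal N$.

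Apply this to the trivial character and take $\mathcal N$-invariants. This gives $\alpha=1$, so $[g]=1$, and the lemma follows. ∎

### 4.3 Proof of Theorem 8

Let $L$ be the Galois closure over $\mathbf Q$ of the field of $\psi$. It is a CM field, so complex conjugation $j$ is central in $\mathcal G=\mathrm{Gal}(L/\mathbf Q)$. Fix $\iota$ on $G_{\mathbf Q}$. Let $S$ consist of $p$ and the rational primes ramified in $L$, and let $T$ consist of one further rational prime. Over subfields of $L$, use the restriction of $\iota$ and the primes above $S$ and $T$.

Let $V=\bigoplus_i\mathrm{Ind}_{U_i}^{\mathcal G}\psi_i$, with $j\in U_i$ and each $\psi_i$ linear and odd. *We claim that $\prod_i\varepsilon(\psi_i)$ depends only on $V$.*

Invert $p$. Shapiro's lemma identifies $C_S^T(V\otimes\Lambda(\iota))$ with the direct sum of the complexes for the $\psi_i\iota$. It does the same for $C_\emptyset^T(V)$ and the triangles (1). It also respects the canonical trivializations of the determinant lines of the $U_v$. To see this, twist Frobenius by an indeterminate $x$. The differentials then have nonzero determinant, and the assertion becomes the usual identity
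$$\det(1-x\,\mathrm{Fr}_\ell^{-1}\mid V^{I_\ell})=\prod_i\prod_{v\mid\ell}\big(1-x^{f(v/\ell)}\psi_i^{-1}(v)\big).$$
Now specialize to $x=1$.

By the Artin formalism, $\prod_i\theta_\emptyset^T(\psi_i)$ depends only on $V$. So does $\prod_i\theta_S^T(\psi_i\iota)$, which is determined by its values at the points where $1+s$ is a $p$-power root of unity. Thus every ingredient of $\prod_i\varepsilon(\psi_i)$ depends only on $V$, proving the claim.

Consequently $\varepsilon$ extends to a homomorphism on the group of virtual characters generated by such $V$.

Apply Lemma 9 to $\mathrm{Ind}_{G_F}^{G_{\mathbf Q}}\psi$, with $\mathcal N=\mathrm{Gal}(L/L\cap\mathbf Q(\mu_{p^\infty}))$. We may assume each subgroup $U$ contains $j$, by first inducing to $U\langle j\rangle$. Discarding the even terms, we express $\mathrm{Ind}\,\psi$ as an integral combination of two kinds of character.

* Inductions of odd characters of the kind treated in §4.1. These have $\varepsilon=1$.
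* Odd Dirichlet characters $\alpha$ of $p$-power conductor. These are ramified at $p$, so $\delta_\emptyset z(\alpha)=\delta_{\{p\}}z(\alpha)=\theta_{\{p\}}^T(\alpha)=\theta_\emptyset^T(\alpha)$. Again $\varepsilon=1$.

Hence $\varepsilon(\psi)=1$. ∎

## 5. Proof of Theorem 1

Write $G=\Delta\times P$, with $P$ the Sylow $p$-subgroup. It suffices to prove the theorem, for every odd $p$, over each local factor $R=O[P]$ of $\mathbf Z_p[G]^-$. Here $O=\mathbf Z_p[\chi]$ for an odd character $\chi$ of $G/P$. Let $\kappa:G_F\to R^\times$ be the tautological character, and $S$ the set of finite primes ramified in $H$.

Deleting the $p$-adic primes from $T$ changes neither side. If $\mu_p\subset H$, the hypothesis on $T$ guarantees that some prime remains. So $(S,T)$ is admissible.

**The class group.** Put $M=R(\kappa)\otimes\mathbf Q_p/\mathbf Z_p$. Since $R$ is projective over $\mathbf Z_p[G]$, the sequence $0\to R\to R[1/p]\to M\to0$ stays exact on inertia invariants, and $M$ is cohomologically trivial for $G$.

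The complex $C_\emptyset^T(R[1/p](\kappa))$ is acyclic. So $C=C_\emptyset^T(R(\kappa))$ has $H^0(C)=H^1(C)=0$. Inflation–restriction and class field theory give
$$H^2(C)=H^1(C_\emptyset^T(M))=\mathrm{Hom}_G(\mathrm{Cl}^T(H),M).$$
This is the $R$-component of $\mathrm{Cl}^T(H)^\vee$ with its action twisted by $\#$.

Let $S_0$ be the set of $v\in S$ such that $\chi$ is trivial on the decomposition group. For $v\in S\setminus S_0$, either $n_v=0$ in $R$ or $1-\sigma_v^{-1}$ is a unit. In both cases $U_v(R(\kappa))$ is acyclic and $n_v\in(1-\sigma_v^{-1}e_v)R$. Writing $n_J=\prod_{v\in J}n_v$, we must therefore prove
$$\mathrm{Fitt}_RH^2(C)=\big(n_J\Theta_{S\setminus J}^T:\ J\subset S_0\big).\tag{7}$$

**A presentation.** Represent $C_S^T(R(\kappa))$ by $[R^m\xrightarrow{A}R^m]$. By (1), $C$ is the cone of a morphism
$$\bigoplus_{v\in S_0}\big[n_vR\xrightarrow{1-\sigma_v^{-1}}n_vR\big]\longrightarrow\big[R^m\xrightarrow{A}R^m\big]$$
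of complexes in degrees 1 and 2. It is represented by a chain map, because $\mathrm{Ext}_R^i(n_vR,R)=\mathrm{Ext}_O^i(n_vR,O)=0$ for $i>0$. The images of $n_v$ in the two degrees are $I_v$-invariant, so they have the form $n_vx_v$ and $n_vy_v$, with $x_v,y_v\in R^m$. They satisfy
$$n_vAx_v=(1-\sigma_v^{-1})n_vy_v.\tag{8}$$

The $x_v$ are linearly independent modulo the maximal ideal. Indeed, let $n_P=\sum_{g\in P}g$. It generates the socle of $R/p$, and so lies in each nonzero ideal $n_vR/p\subset R/p$. A relation $\sum\lambda_vx_v\equiv0$ makes $(\lambda_vn_P)_v$ a degree zero cocycle of the cone modulo $p$. This cocycle must vanish, since $H^0(C)=H^1(C)=0$.

We may therefore assume that the $x_v$ are standard basis vectors, so that the $Ax_v$ are columns of $A$.

**The minors.** The module $H^2(C)$ is presented by $A$ together with the extra columns $n_vy_v$. By (8), $Ax_v\wedge n_vy_v=0$. So a nonzero $m\times m$ minor uses exactly one column from each such pair, and all the other columns of $A$. Let $A_J$ be obtained from $A$ by replacing $Ax_v$ with $y_v$ for $v\in J$. Then
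$$\mathrm{Fitt}_RH^2(C)=(n_J\det A_J:\ J\subset S_0).$$

Write the element $z(\kappa)$ of Corollary 7 as $u$ times the standard basis of $D(\kappa)$, with $u\in R$. We claim that
$$u\,n_J\det A_J=n_J\Theta_{S\setminus J}^T.\tag{9}$$
It suffices to check this at each character $\psi$ of $R$. If $\psi$ is ramified at a prime of $J$, both sides vanish.

Otherwise $\psi(n_v)\neq0$ for $v\in J$. Then $C_{S\setminus J}^T(E(\psi))$ is the cone of the chain map sending the generators of $U_v(E(\psi))$ to $x_v$ and $y_v$, for $v\in J$. Cancelling these basis vectors $x_v$ leaves the two-term complex with matrix $\psi(A_J)$. Hence $\delta_{S\setminus J}z(\psi)=\psi(u\det A_J)$. By Theorem 8 this equals $\theta_{S\setminus J}^T(\psi)$, which proves (9).

Thus the right side of (7) is $u$ times the left side.

**The element $u$ is a unit.** It suffices to show that its augmentation $u_\chi\in O$ is a unit. Put $H_0=H^P$. By base change, $u_\chi$ is, up to a unit, the element $u$ attached to $H_0$ and $\chi$.

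Since $p\nmid[H_0:F]$, the ideals $(n_v,1-\sigma_v^{-1}e_v)$ for $H_0$ are trivial at $p$. So what we have just proved reads
$$u_\chi\,\mathrm{Fitt}_O\big(\mathrm{Cl}^T(H_0)\otimes_{\mathbf Z[\Delta],\chi}O\big)=(\theta_\emptyset^T(\chi)).$$
Take indices in $O$ and multiply over the local factors. With $\sim$ denoting equality up to a $p$-adic unit, we obtain
$$|\mathrm{Cl}^T(H_0)_p^-|\cdot\prod|O/u_\chi|\ \sim\prod_{\chi\text{ odd}}\theta_\emptyset^T(\chi).$$

The analytic class number formula gives $\prod_{\chi\text{ odd}}L(\chi,0)\sim|\mathrm{Cl}(H_0)_p^-|/|\mu(H_0)_p|$. In the exact sequence
$$0\to\mu(H_0)_p\to\Big(\prod_{w\mid T}(\mathcal O_{H_0}/w)^\times\Big)_p^-\to\mathrm{Cl}^T(H_0)_p^-\to\mathrm{Cl}(H_0)_p^-\to0,$$
the second group has order $\sim\prod_{\chi\text{ odd}}\prod_{v\in T}(1-\chi^{-1}(v)\mathrm Nv)$. Hence $\prod_{\chi\text{ odd}}\theta_\emptyset^T(\chi)\sim|\mathrm{Cl}^T(H_0)_p^-|$, and every $u_\chi$ is a unit. This proves (7), and with it Theorem 1. ∎
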